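\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\jb}{{\boldsymbol{j}}}
\newcommand{\eps}{\varepsilon}

\title{The optimal stability time for the nonlinear Schr\"odinger equation with a typical convolution potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
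We determine the stability time $T_\eps$ of analytic or Gevrey solutions of size $\eps$ of
$$
iu_t=-\Delta u+V\star u+\partial_{\bar u}g(u,\bar u),\qquad x\in\T^d .
$$
For every nonzero gauge invariant nonlinearity and almost every potential $V$, we show that $\ln T_\eps$ is of order $|\ln\eps|^2/\ln|\ln\eps|$, as predicted by Bourgain, with one exception: for analytic data on the circle it is of order $|\ln\eps|^2$. The lower bounds hold for every analytic $g$. The upper bounds come from solutions whose norm grows from $\eps$ to $1/\eps$, whatever loss of radius is allowed.
\end{abstract}

\tableofcontents

\section{Introduction and statements}

We study the time during which small and very regular solutions of
\begin{equation}\label{nls}
iu_t=-\Delta u+V\star u+\partial_{\bar u}g(u,\bar u),\qquad x\in\T^d,\quad t\in\R,
\end{equation}
remain small. The function $g$ is analytic near $0\in\C^2$, vanishes there to order at least three, and $g(z,\bar z)$ is real. The operator $V\star$ multiplies the Fourier coefficient of index $a\in\Z^d$ by a real number $v_a$. The main examples are the gauge invariant functions $g=G(|u|^2)$, which give in particular the nonlinearities $\pm|u|^{2p}u$.

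For typical $V$, Bambusi and Gr\'ebert \cite{BG06} proved stability in high Sobolev norms over polynomial times. Faou and Gr\'ebert \cite{FG} then showed that a datum of size $\eps$ in a complex strip of width $2\rho$ gives a solution of size $O(\eps)$ in the strip of width $\rho/2$, up to the time $\exp(c|\ln\eps|^{1+\beta})$, for any $\beta<1$. Gevrey data on the circle were treated by Biasco, Massetti and Procesi \cite{BMP}. Following Bourgain \cite[(2.14)]{Bou04}, the optimal time in such problems is expected to be
\begin{equation}\label{bourgain}
\exp\Big(c\,\frac{|\ln\eps|^2}{\ln|\ln\eps|}\Big).
\end{equation}
It has been reached in \cite{BG22} for special multipliers, constant on dyadic blocks, and in \cite{BCGW} for most Gevrey data of the Schr\"odinger--Poisson equation.

The closest work to ours is that of Yu and Li \cite{YL}. They obtain the time \eqref{bourgain} for all small Gevrey data in a class of equations on the circle, which contains gauge invariant equations \eqref{nls} with a typical even potential. They also prove that this time is sharp \emph{for the class}. To this end they build a nonlocal equation, with frequencies and nonlinearity designed for the purpose, in which the norm is multiplied by a fixed factor along a sequence $\eps_n\to0$. This leaves open the optimal time for \eqref{nls} itself. The instability theorem of Guardia \cite{Gua} for the cubic equation \eqref{nls} on $\T^2$, which extends \cite{CKSTT}, concerns Sobolev norms and much longer times.

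\medskip
To state our results, fix $m>0$ and $R>0$. As in \cite{FG}, where $m>d/2$, we denote by $\W_m$ the probability space of potentials whose coefficients $v_a$ are independent and uniformly distributed in
$$
\big[-\tfrac R2(1+|a|)^{-m},\ \tfrac R2(1+|a|)^{-m}\big].
$$
Fix also $0<\theta\le1$. For $\rho\ge0$, let $\Lc_\rho$ be the space of functions $u=\sum\xi_ae^{ia\cdot x}$ such that
$$
\|u\|_\rho=\sum_{a\in\Z^d}e^{\rho|a|^\theta}|\xi_a|<\infty .
$$
For $\rho>0$ these functions are analytic if $\theta=1$ and Gevrey if $\theta<1$. Solutions are understood in the sense of Duhamel's formula. Finally, set
$$
\Phi(\lambda)=\begin{cases}\lambda^2&\text{if } d=1\text{ and }\theta=1,\\ \lambda^2/\ln\lambda&\text{otherwise.}\end{cases}
$$

\begin{theorem}\label{stab}
There is a set $\Vc\subset\W_m$ of full measure with the following property. For $V\in\Vc$, any $g$ as above and $0<\rho'<\rho$, there are $c,\eps_0>0$ such that, if $\|u(0)\|_\rho\le\eps\le\eps_0$, then the solution of \eqref{nls} exists in $\Lc_{\rho'}$ for $|t|\le e^{c\Phi(|\ln\eps|)}$, and for these times
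\begin{equation}\label{stabest}
\|u(t)\|_{\rho'}\le2\eps,\qquad \sum_{a\in\Z^d}e^{\rho'|a|^\theta}\big||\xi_a(t)|-|\xi_a(0)|\big|\le\eps^{7/4}.
\end{equation}
\end{theorem}

Our main result is that this time cannot be improved.

\begin{theorem}\label{instab}
Let $g=G(|u|^2)$ with $G\not\equiv0$. There is a set $\Vc_G\subset\W_m$ of full measure with the following property. For $V\in\Vc_G$ and $0<\rho'\le\rho$, there are $C,\eps_0>0$ such that, for every $0<\eps\le\eps_0$, equation \eqref{nls} has a solution $u\in C([0,T];\Lc_0)$ satisfying
$$
\|u(0)\|_\rho\le\eps,\qquad \|u(T)\|_{\rho'}\in[1/\eps,+\infty],\qquad T\le e^{C\Phi(|\ln\eps|)} .
$$
\end{theorem}

Given $0<\rho'<\rho$, let $T_\eps$ be the supremum of the times during which all solutions with $\|u(0)\|_\rho\le\eps$ satisfy $\|u(t)\|_{\rho'}\le2\eps$. For every nonzero gauge invariant nonlinearity and almost every $V$, the two theorems give
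$$
c\,\Phi(|\ln\eps|)\le\ln T_\eps\le C\,\Phi(|\ln\eps|)\qquad\text{for all small }\eps .
$$
Thus \eqref{bourgain} is the true time for Gevrey data in every dimension, and for analytic data when $d\ge2$. For analytic data on the circle the true time is longer. In no case does the time $\exp(\eps^{-a})$ of the finite dimensional theory \cite{Nek} hold.

When $\theta=1$, the supremum $|u|_\rho$ of $u$ on the strip of width $\rho$ satisfies $|u|_\rho\le\|u\|_\rho\le C|u|_{\rho_1}$ for $\rho<\rho_1$. Since the radii are arbitrary, both theorems hold in these norms as well, with $C\eps$ in place of $2\eps$. In particular Theorem \ref{stab}, applied with the radii $3\rho/2$ and $\rho$, contains the main theorem of \cite{FG}.

\medskip
We work in the $\ell^1$ framework of \cite{FG}. Three further ingredients are needed.
\begin{itemize}
\item For stability, we sort the monomials by the \emph{sum} of their indices other than the two largest, and not by the third largest index. Such sums were used by Bourgain \cite{Bou05} with a strictly concave weight. Here a truncated weight plays the same role. On the circle, the divisors are then counted by partitions, and this removes the factor $\ln|\ln\eps|$.

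\item For instability, we find in a typical potential almost exact resonances of very high order, which link high modes $j_0,\dots,j_s$ with $|j_s|\gg|j_0|$. This is a random subset sum problem, in the spirit of Lueker \cite{Lue}. We make these resonances exact through the dependence of the frequencies on the actions, which was used in \cite{KP} to avoid resonances. A tiny amplitude then travels from $j_0$ to $j_s$ under an essentially linear equation.

\item Since the nonlinearity is given, we must bound from below the resonant coefficients of the normal form. They are sums over trees, with both signs. We arrange that some edges carry an extremal momentum, so that the corresponding coefficient of $V$ enters the sum through one simple pole. Large cancellations are then unlikely.
\end{itemize}

Let us also say what is not proved. The constants $c$ and $C$ do not match, and Theorem \ref{instab} does not cover nonlinearities without gauge invariance. The unstable data are special, and the amplitude which is transported is too small to produce growth of Sobolev norms.

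\section{Setting and hypothesis}

Throughout, $\lambda$ is a large integer, comparable to $|\ln\eps|$, and
$$
\gamma=e^{-\lambda/100},\qquad \delta=\gamma^2=e^{-\lambda/50}.
$$
The letters $c,C$ denote positive constants independent of $\lambda$. Inequalities are asserted for $\lambda$ large enough.

\subsection{Hamiltonian formalism}

In Fourier variables, \eqref{nls} reads $i\dot\xi_a=\partial H/\partial\bar\xi_a$, where $H=H_0+P$ and
$$
H_0=\sum_a\omega_a|\xi_a|^2,\qquad\omega_a=|a|^2+v_a,\qquad P=(2\pi)^{-d}\int_{\T^d}g(u,\bar u)\,dx .
$$
We write $X_F$ for the vector field of a Hamiltonian $F$, and $\{\cdot,\cdot\}$ for the Poisson bracket. A \emph{weight} is an even subadditive function $w:\Z^d\to[0,\infty)$, and $\|\xi\|_w=\sum e^{w(a)}|\xi_a|$. The norm $\|\cdot\|_\rho$ corresponds to $w(a)=\rho|a|^\theta$.

Put $z_{(a,1)}=\xi_a$ and $z_{(a,-1)}=\bar\xi_a$. A multi-index $\jb=(a_i,\sigma_i)_{1\le i\le n}$, with $\sigma_i=\pm1$, defines the monomial $z_\jb=\prod z_{(a_i,\sigma_i)}$. Its \emph{exponent} is the integer sequence
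$$
k(\jb)=\sum_i\sigma_i[a_i],
$$
where $[a]$ is the sequence equal to $1$ at $a$ and to $0$ elsewhere. A finitely supported integer sequence $k$ has length $|k|=\sum|k_a|$, \emph{mass} $\sum k_a$, \emph{momentum} $\sum k_aa$ and \emph{divisor} $k\cdot\omega=\sum k_a\omega_a$. Every monomial with exponent $k$ is a product of actions $|\xi_a|^2$ and of
$$
\xi^k=\prod_{k_a>0}\xi_a^{k_a}\prod_{k_a<0}\bar\xi_a^{\,|k_a|}.
$$

\subsection{Space of polynomials}

Let $\Pc_n$ be the space of polynomials $F=\sum F_\jb z_\jb$, homogeneous of degree $n$, whose monomials have zero momentum and whose coefficients are symmetric and bounded. We set $\|F\|=\sup|F_\jb|$. The next estimates are those of \cite{FG}.

\begin{lemma}\label{poly}
For $F\in\Pc_n$, $F'\in\Pc_{n'}$ and any weight $w$,
$$
\|X_F(\xi)\|_w\le n\|F\|\,(2\|\xi\|_w)^{n-1},\qquad\|\{F,F'\}\|\le2nn'\|F\|\,\|F'\| .
$$
\end{lemma}

\begin{proof}
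In a term of $\partial F/\partial\bar\xi_a$, the remaining $n-1$ indices satisfy $a=\sum\sigma_ia_i$. They determine $a$, and $w(a)\le\sum w(a_i)$. Summing the moduli of all terms gives the first bound. In a coefficient of the bracket, zero momentum leaves two choices for the contracted index $(a,\sigma)$. Symmetrization does not increase the norm, and the second bound follows.
\end{proof}

A series $F=\sum_{n\ge3}F_n$, with $F_n\in\Pc_n$, is called \emph{$\delta$-bounded} if $\|F_n\|\le\delta^{2-n}$ for all $n$. In that case
\begin{equation}\label{field}
\|X_F(\xi)\|_w\le C\|\xi\|_w^2/\delta\qquad\text{for }\|\xi\|_w\le\delta/4,
\end{equation}
and this is a bound on the sum of the moduli of all terms. Let $X$ be a part of $X_F$ in which each term has at least $N$ factors with indices in a set $S'\subset\Z^d$. Multiplying the restriction $\xi_{S'}$ by $\delta/(8\|\xi_{S'}\|_0)$ and applying \eqref{field}, we get
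\begin{equation}\label{gain}
\|X(\xi)\|_0\le C\big(8\|\xi_{S'}\|_0/\delta\big)^N\qquad\text{for }\|\xi\|_0\le\delta/8 .
\end{equation}

\subsection{Nonlinearity}

For a series $F$ and $\varrho>0$, put $[F]_\varrho=\sum_{n\ge3}\|F_n\|\varrho^{n-2}$. Integration over $\T^d$ leaves in $P$ only monomials of zero momentum, and the Cauchy estimates for $g$ give $\|P_n\|\le C^n$. Hence there is a constant $M$ such that
\begin{equation}\label{Pbound}
[P]_\varrho\le M\varrho\qquad\text{for small }\varrho .
\end{equation}
If $g=G(|u|^2)$, the monomials of $P$ also have zero mass.

\subsection{Non resonance condition}

The following statement serves in both theorems. It is proved in Appendix \ref{appA}. We set $\eta=\frac1{800}(1+d/m)^{-1}$.

\begin{proposition}\label{nonres}
Let $\Tc$ be a set of at most $e^{\eta\lambda}$ integer sequences $k'$, each satisfying $\sum|k'_a|(1+|a|)\le\lambda^{8/\theta}$. With probability at least $1-e^{-\eta\lambda}$, we have $|k\cdot\omega|\ge2\gamma$ for all nonzero $k$ of zero momentum of the form
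$$
k=k'+k'',\qquad k'\in\Tc,\quad|k''|\le2 .
$$
\end{proposition}

\subsection{Normal forms}

We use the classical Birkhoff procedure in the following form.

\begin{proposition}\label{NF}
Let $\Ec$ be a set of multi-indices of zero momentum and of degree between $3$ and $\lambda^2$, invariant under permutations and under the change of all signs. Assume that
\begin{equation}\label{hyp}
|k(\jb)\cdot\omega|\ge\gamma\qquad\text{for all }\jb\in\Ec .
\end{equation}
Then there is a canonical transformation $\tau$ such that $H\circ\tau=H_0+F$, where $F$ is real, $\delta$-bounded, and has no monomial in $\Ec$. For every weight $w$, the maps $\tau^{\pm1}$ are defined on the ball $\|\xi\|_w\le c\delta$, where
\begin{equation}\label{tau}
\|\tau^{\pm1}(\xi)-\xi\|_w\le C\|\xi\|_w^2/\delta ,
\end{equation}
and $\tau$ sends the solutions of $H_0+F$ in this ball to solutions of $H$. Moreover:
\begin{itemize}
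\item[(i)] up to the lowest degree present in $P$, the series $F$ is $P$ with the monomials of $\Ec$ removed;
\item[(ii)] $\tau$ commutes with translations in $x$; if all monomials of $P$ have zero mass, so do those of $F$, and $\tau$ commutes with $\xi\mapsto e^{i\phi}\xi$;
\item[(iii)] each coefficient of $F$ is a polynomial in the numbers $1/(k(\jb)\cdot\omega)$, $\jb\in\Ec$, and $F$ remains $\delta$-bounded for complex frequencies satisfying \eqref{hyp}.
\end{itemize}
\end{proposition}

\begin{proof}
Start with $F=P$ and $\varrho=2\delta$, and treat the degrees $\ell=3,\dots,\lambda^2$ in turn. We maintain the bounds $[F]_\varrho\le2M\delta$ and $\varrho\ge\delta$, which hold initially by \eqref{Pbound}.

Let $E$ be the part of $F_\ell$ carried by $\Ec$. Dividing its coefficients by $\pm i\,k(\jb)\cdot\omega$, we obtain $\chi\in\Pc_\ell$ with $\mathrm{ad}_\chi H_0=-E$ and $\|\chi\|\le\|F_\ell\|/\gamma$. Here $\mathrm{ad}_\chi$ is the derivative along $X_\chi$. The time one flow of $\chi$ transforms $H_0+F$ into $H_0+F^+$, where
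$$
F^+=F-E+\sum_{i\ge1}\frac1{i!}\,\mathrm{ad}_\chi^{\,i}\Big(F-\frac E{i+1}\Big).
$$
This removes $E$ and changes nothing else in degree at most $\ell$. Put
$$
x=2\ell^2\|\chi\|\varrho^{\ell-2}\le4M\lambda^4\delta/\gamma\le1/(6\lambda^2).
$$
For $F'\in\Pc_n$, Lemma \ref{poly} and the inequality $n+i(\ell-2)\le\ell(n+i)$ give
$$
\frac1{i!}\|\mathrm{ad}_\chi^{\,i}F'\|\,\varrho^{i(\ell-2)}\le\binom{n+i-1}{i}x^i\|F'\| .
$$
The sum over $i\geq0$ of the factors on the right is $(1-x)^{-n}\le(1-x)^{-3(n-2)}$. Since $\|F_\ell-E/(i+1)\|\le\|F_\ell\|$, we deduce that $[F^+]_{\varrho(1-x)^3}\le[F]_\varrho$. Over all the steps, $\varrho$ is multiplied by at least $(1-1/(6\lambda^2))^{3\lambda^2}\ge1/2$. This closes the induction, and the final series is $\delta$-bounded.

The generators satisfy $\|\chi\|\le\delta^{2-\ell}$. So Lemma \ref{poly}, summed over $\ell$, gives \eqref{tau} for the composition $\tau$ of their flows. Assertions (i)--(iii) follow from the construction, because each coefficient of a bracket is a finite sum.

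It remains to justify the conjugacy of the flows, as $H_0$ is unbounded. It is classical for the Galerkin truncations of $H$. All the above bounds are uniform in the truncation, and each coefficient of $F$ and of the generators is eventually independent of it. By dominated convergence, the corresponding vector fields converge uniformly on compact sets, and they have uniform Lipschitz constants. Duhamel's formula and Gronwall's lemma allow us to pass to the limit.
\end{proof}

\section{Proof of the stability theorem}

\subsection{Normal form result}

Let $c_1>0$ be small, and set $N=c_1\Phi(\lambda)$, $r=\lfloor N/\lambda\rfloor$ and
$$
\Tc=\Big\{k:\ |k|\le r,\ \ \sum|k_a|\,|a|^\theta\le2N\Big\}.
$$
We claim that $\#\Tc\le e^{\eta\lambda}$ if $c_1=c_1(d,m,\theta)$ is small enough. When $(d,\theta)\ne(1,1)$, we have $\#\Tc\le(CN^{d/\theta})^r\le e^{Cc_1\lambda}$. When $d=\theta=1$, we have for every $x>0$
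$$
\#\Tc\le(2r+1)\,e^{2xN}\prod_{a\ne0}\frac{1+e^{-x|a|}}{1-e^{-x|a|}}\le(2r+1)\,e^{2xN+C/x}.
$$
The choice $x=N^{-1/2}$ gives $\#\Tc\le(2r+1)e^{C\sqrt{c_1}\lambda}$, and the claim follows.

By the Borel--Cantelli lemma, for $V$ in a set $\Vc$ of full measure, the conclusion of Proposition \ref{nonres} holds for all large $\lambda$. Fix $V\in\Vc$ and take $\lambda=\lfloor|\ln\eps|\rfloor$. Let $\Ec$ consist of the multi-indices of zero momentum, of degree between $3$ and $r$, and of nonzero exponent, which satisfy
$$
\sum_{i\ge3}|a_i|^\theta\le2N\qquad\text{once ordered so that }|a_1|\ge|a_2|\ge\cdots.
$$
Then \eqref{hyp} holds. Proposition \ref{NF} gives $F=Z+F'+F''$, where $Z$ depends only on the actions, the monomials of $F'$ satisfy $\sum_{i\ge3}|a_i|^\theta>2N$, and those of $F''$ have degree larger than $r$.

\subsection{Bootstrap argument}

We use the weight
$$
w(a)=\rho'|a|^\theta+(\rho-\rho')\min(|a|^\theta,N),
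$$
for which $\|\cdot\|_{\rho'}\le\|\cdot\|_w\le\|\cdot\|_\rho$. Every monomial of $F'$ satisfies
$$
\sum_{i\ge2}\min(|a_i|^\theta,N)\ge2N .
$$
Indeed, if $|a_2|^\theta<N$, no term is truncated. Otherwise the term $i=2$ contributes $N$, and the others contribute at least $N$. The same inequality holds a fortiori if we omit any other index in place of $a_1$. With zero momentum, this gives for every $i$
$$
w(a_i)\le\sum_{i'\ne i}w(a_{i'})-(\rho-\rho')N .
$$
The proof of Lemma \ref{poly} now yields, for $\|y\|_w\le2\eps$,
$$
\|X_{F'}(y)\|_w\le Ce^{-(\rho-\rho')N}\eps^2/\delta,\qquad
\|X_{F''}(y)\|_w\le\sum_{n>r}n\delta^{2-n}(4\eps)^{n-1}\le\eps^2e^{-N/2}.
$$

Let $y(t)$ be the solution of $H_0+F$ with $y(0)=\tau^{-1}(\xi(0))$. By \eqref{tau}, $\tau^{\pm1}$ differ from the identity by at most $\eps^{1.9}$ on the ball of radius $2\eps$. The Hamiltonian $H_0+Z$ only rotates each coordinate. Hence, as long as $\|y\|_w\le2\eps$ and $|t|\le\exp(\frac12\min(1,\rho-\rho')N)$,
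$$
\sum_ae^{w(a)}\big||y_a(t)|-|y_a(0)|\big|\le|t|\sup\|X_{F'+F''}\|_w\le2\eps^2 .
$$
By continuity, $y$ exists and stays in the ball on this whole time interval. Returning to $\xi(t)=\tau(y(t))$, we obtain \eqref{stabest}. This proves Theorem \ref{stab}.\qed

\section{Proof of the instability theorem}

Let $g=G(|u|^2)$, and let $G^{(p+1)}(0)$, $p\ge1$, be the first nonzero derivative of $G$ at $0$. The norms are monotone in the radius, and a countable intersection of sets of full measure has full measure. We may therefore assume that $\rho\ge2$ is an integer and that $\rho'=1/\rho$. In this section $\lambda$ is a power of $2$.

\subsection{Resonant chains}

\paragraph{Parameters.} Fix integers
$$
\nu\ge(9\rho^2)^{1/\theta},\qquad Q\ge(\nu+2)(50p)^{1/\theta},\qquad s=2p\nu Q^2 .
$$
If $d=\theta=1$, let $q\ge16$ be a large fixed integer. Otherwise let $q=\lfloor\lambda^{\min(1,\,d/\theta-1)/2}\rfloor$. Put $\mu=e^{-p(2p+1)\lambda}$, and let $r$ be the least integer such that
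\begin{equation}\label{defr}
(q/8)^r\ge1/\mu\qquad\text{and}\qquad p\text{ divides }r+1 .
\end{equation}
Then $r\to\infty$, and in both cases we can make $r/\lambda$ as small as we wish. Next let $K\ge p$ be a large constant, chosen after $q$ when $q$ is fixed, and set
$$
B=K\lambda,\qquad L=rB,\qquad D=\big\lceil(10^5s^2L)^{1/\theta}\big\rceil .
$$
Note that $L\le C\Phi(\lambda)$ and $L/\lambda\to\infty$.

\paragraph{Cores.} Call $k$ \emph{neutral} if its mass, its momentum and $\sum k_a|a|^2$ all vanish. In that case $k\cdot\omega=k\cdot v$. With $e_1=(1,0,\dots,0)$, define
\begin{align*}
j_l&=4pQ(l+2pQ^2)De_1\quad(0\le l\le s),& b_0&=2QDe_1,\\
b_l&=(2l+6pQ^2-1)De_1\quad(1\le l\le s),& b_l'&=(2l+2pQ^2-1)De_1\quad(1\le l\le s).
\end{align*}
We have $j_l-j_{l-1}=2pb_0$ and $|j_l|^2-|j_{l-1}|^2=2p(|b_l|^2-|b'_l|^2)$. So the \emph{cores}
$$
\mathfrak c^l=[j_{l-1}]-[j_l]+p\big([b_l]+[-b_l]-[b'_l]-[-b'_l]+[b_0]-[-b_0]\big),\qquad1\le l\le s,
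$$
are neutral. We call the modes $\pm b_0,\pm b_l,\pm b'_l$ \emph{reservoirs}. Our choices give
\begin{equation}\label{sizes}
|j_s|=(\nu+1)|j_0|,\qquad|b|^\theta\le|j_0|^\theta/(50p)\quad\text{for every reservoir }b .
\end{equation}
The amplitudes of all these modes will be powers of
\begin{equation}\label{alpha}
\alpha=e^{-\rho|j_0|^\theta/25},\qquad\text{where}\qquad4000\rho s^2L\le|\ln\alpha|\le C_0L .
\end{equation}
It is important that $C_0$ does not depend on $q$ or $K$.

\paragraph{Blocks.} If the first coordinate of $a$ is positive, the \emph{block}
$$
\mathfrak b(a)=\sum_\pm\Big([\pm a]-3[\pm(a+e_1)]+3[\pm(a+2e_1)]-[\pm(a+3e_1)]\Big)
$$
has length $16$. It is neutral, since third differences annihilate quadratic polynomials. For each $l=1,\dots,s$ we fix:
\begin{itemize}
\item $r$ groups of $q$ \emph{ordinary} blocks, supported in $B^{1/\theta}\le|a|\le2B^{1/\theta}$;
\item $\lfloor\sqrt\lambda\rfloor$ \emph{tuning} blocks, supported in $\frac12(\frac\lambda{2\rho})^{1/\theta}\le|a|\le(\frac\lambda{2\rho})^{1/\theta}$.
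\end{itemize}
All the supports are taken disjoint. This is possible for large $K$, since the two shells have room for $cB^{d/\theta}$ and $c\lambda^{d/\theta}$ blocks respectively, with $c$ independent of $K$.

\begin{definition}
A chain is a family $(k^1,\dots,k^s)$ in which $k^l$ is the sum of $\mathfrak c^l$, of one tuning block attached to $l$, and of one block from each of the $r$ groups attached to $l$, the latter with arbitrary signs.
\end{definition}

Each $k^l$ is neutral and has length
$$
n=16(r+1)+6p+2\le17r .
$$
By \eqref{defr}, the number of chains is at most
\begin{equation}\label{count}
\big(\lambda(2q)^r\big)^s\le\lambda^C16^{rs}\mu^{-s}.
\end{equation}
The next result is proved in Appendix \ref{appB}.

\begin{proposition}\label{exist}
With probability at least $1-C\lambda^{-1/4}$, there is a chain such that $k^l\cdot\omega\in[\mu,2\mu]$ for all $l$.
\end{proposition}

\subsection{Resonant normal form}

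Until the end of Lemma \ref{cartan} the chain is fixed, independently of $V$. All constants are uniform with respect to the chain.

In the tuning block of $k^l$, select a \emph{tuning mode} $a_l^*$ at which $k^l$ equals $\operatorname{sign}G^{(p+1)}(0)$. Let $S_0$ be the set of all other modes in the blocks of the chain, so that $\#S_0\le8(r+1)s$. Let $S$ consist of $0$, the tuning modes, $S_0$ and the reservoirs. The modes outside $S$, which include $j_0,\dots,j_s$, are called \emph{normal}. Put
$$
N_0=\lceil100|\ln\alpha|/B\rceil,\qquad\text{so that}\qquad n\le N_0\le101\,C_0r .
$$
A monomial of zero momentum is \emph{relevant} if its degree is between $3$ and $\lambda^2$, and if it has at most two normal factors and at most $N_0$ factors in $S_0$. Let $\Lambda=\Z k^1+\dots+\Z k^s$. We take for $\Ec$ the set of relevant multi-indices whose exponent is not in $\Lambda$.

We describe the potential by the coordinates
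$$
v'=(v_a)_{a\notin\{a_1^*,\dots,a_s^*\}},\qquad\Omega=(k^l\cdot\omega)_{1\le l\le s}.
$$
Given $v'$, the vector $\Omega$ has density at most $\lambda^C$. The frequencies are affine functions $\omega(\Omega)$, which we extend to $\Omega\in\C^s$. We write $\omega^0=\omega(0)$. Only the frequencies of the tuning modes depend on $\Omega$, and $\omega^0_{a_l^*}$ depends only on the coordinates of $v'$ in the support of $k^l$.

\begin{lemma}\label{isolated}
Outside a set of $v'$ of probability at most $e^{-\eta\lambda}$, condition \eqref{hyp} holds for $\omega(\Omega)$ whenever $|\Omega|_\infty\le e^{-\lambda}$.
\end{lemma}

\begin{proof}
The map $\pi k=k-\sum_lk_{a^*_l}k^l_{a^*_l}\,k^l$ preserves momentum and has kernel $\Lambda$. The sequence $\pi k$ vanishes at the tuning modes, so $k\cdot\omega^0=\pi k\cdot\omega$, and this number depends only on $v'$.

Split the exponent of a relevant monomial as $k'+k''$, where $k'$ is supported in $S$ and $k''$ outside $S$. Then $|k''|\le2$ and $\pi k=\pi k'+k''$. There are at most $2^{2\#S_0+N_0}$ choices for the restriction of $k'$ to $S_0$. The set $S\setminus S_0$ has bounded cardinality, so there are at most $\lambda^C$ choices for the rest. The set $\Tc$ of all $\pi k'$ thus has at most $e^{\eta\lambda}$ elements once $r/\lambda$ is small.

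We also have $|\pi k'|\le\lambda^4$, and the modes involved are $O(\lambda^{2/\theta})$. Proposition \ref{nonres} therefore gives $|k\cdot\omega^0|\ge2\gamma$ on $\Ec$. Finally $|k\cdot(\omega(\Omega)-\omega^0)|\le\lambda^2e^{-\lambda}\le\gamma$.
\end{proof}

For such $v'$, Proposition \ref{NF} provides a series $F$ whose coefficients are holomorphic in $\Omega$. Its relevant monomials have their exponents in $\Lambda$. The normal part of $\sum m_lk^l$ is $\sum_{l=0}^s(m_{l+1}-m_l)[j_l]$, with $m_0=m_{s+1}=0$. Hence these exponents are $0$ or $\pm(k^l+\dots+k^{l'})$ with $l\le l'$. In the new variables $y$, with $I=(|y_a|^2)_{a\in S}$, we get
\begin{equation}\label{structure}
F=Z(I)+\sum_{a\notin S}Z_a(I)|y_a|^2+\sum_{l=1}^s\big(\beta_l(I)\,y^{k^l}+\text{c.c.}\big)+F^\sharp+F^\flat .
\end{equation}
Here $F^\flat$ collects the monomials which are not relevant, and $F^\sharp$ the relevant ones with $l<l'$. A monomial of $F^\sharp$ has two normal factors, at $j_{l-1}$ and $j_{l'}$. It also has at least $8p$ reservoir factors: at least $4p$ at $\pm b_0$, $2p$ at $\pm b_{l'}$ and $2p$ at $\pm b'_l$.

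Since $F$ is $\delta$-bounded, the moduli of the coefficients of the relevant monomials of degree $i$ with prescribed normal factors add up to at most
\begin{equation}\label{coef}
i^2(2\#S)^i\delta^{2-i}\le e^{i\lambda/40}.
\end{equation}
Define the nonlinear frequencies by
$$
\tilde\omega_a(I)=\omega_a+\partial_{I_a}Z(I)\quad(a\in S),\qquad\tilde\omega_a(I)=\omega_a+Z_a(I)\quad(a\notin S).
$$

We now choose actions which make the $s$ resonances exact. We do so along a complex curve through $(\Omega,I)=(0,0)$. For $\vartheta\in[\frac12,2]^s$ and $\zeta\in\C$ with $|\zeta|\le e^{-p\lambda/2}$, put
\begin{equation}\label{curve}
\begin{gathered}
\Omega=\zeta^{2p+1}\vartheta,\qquad I_0=\zeta^2,\qquad I_{a_l^*}=\zeta^3J_l,\\
I_a=(e^{p\lambda}\zeta)^4e^{-6\rho B}\ \text{ for }a\in S_0,\qquad I_b=(e^{p\lambda}\zeta)^4\alpha^{2/p}\ \text{ for reservoirs }b .
\end{gathered}
\end{equation}
Set $\kappa=\frac{p^2(p+1)^2}{2(p+1)!}|G^{(p+1)}(0)|$.

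\begin{lemma}\label{tuning}
There is a continuous function $J(\zeta,\vartheta)$, holomorphic in $\zeta$ and real for real $\zeta$, such that $|\kappa J_l-\vartheta_l|\le\frac14$ and $k^l\cdot\tilde\omega(I)=0$ for all $l$.
\end{lemma}

\begin{proof}
By Proposition \ref{NF}, $F$ has only even degrees, the lowest being $2p+2$. In that degree its part depending only on the actions is that of $P$, namely
$$
\frac{G^{(p+1)}(0)}{(p+1)!}\sum_{|\mathbf n|=p+1}\binom{p+1}{\mathbf n}^2\prod_a|y_a|^{2\mathbf n_a}.
$$
Write $I_a=0$ for $a\notin S$, and suppose that $|\kappa J-\vartheta|_\infty\le\frac12$. For $a\ne0$, the derivative of the last sum with respect to $|y_a|^2$ is
$$
(p+1)^2I_0^p+p^2(p+1)^2I_0^{p-1}\Big(\sum_{b\ne0}I_b-\frac{I_a}2\Big)+O(\lambda^C|\zeta|^{2p+2}).
$$
The terms independent of $a$ cancel in $k^l\cdot\tilde\omega$, because $k^l$ has zero mass and vanishes at $0$. The actions on the second line of \eqref{curve} have modulus at most $|\zeta|^4$. By \eqref{coef}, the higher degrees contribute $O(e^{p\lambda/5}|\zeta|^{2p+2})$. Therefore
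$$
\zeta^{-2p-1}\,k^l\cdot\tilde\omega(I)=\vartheta_l-\kappa J_l+O(e^{p\lambda/5}|\zeta|).
$$
The error is holomorphic in $(\zeta,J)$, real for real arguments, and uniformly $o(1)$. By the Cauchy estimates, so is the size of its derivative in $J$ on $|\kappa J-\vartheta|_\infty\le\frac14$. The contraction principle concludes the proof.
\end{proof}

Let $f_l(\zeta,\vartheta)$ be the value of $\beta_l(I)$ along \eqref{curve}, with this choice of $J$. It is holomorphic in $\zeta$, and by \eqref{coef}
\begin{equation}\label{fupper}
|f_l|\le2e^{n\lambda/40}.
\end{equation}
Its value $\beta_l^0=f_l(0,\vartheta)$ is the coefficient of $y^{k^l}$ in the normal form associated with the exactly resonant frequencies $\omega^0$.

\subsection{Lower bound on the couplings}

\begin{lemma}\label{tree}
Outside a further set of $v'$ of probability at most $\lambda^Ce^{-\lambda}$, we have $|\beta_l^0|\ge e^{-n\lambda}$ for all $l$.
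\end{lemma}

\begin{proof}
\emph{Step 1: a formula for $\beta^0_l$.} List the factors of $y^{k^l}$ as $(a_i,\sigma_i)$, $1\le i\le n$, the last one being $(j_l,-1)$. We call them \emph{legs}. A set $A\subset\{1,\dots,n\}$ is a \emph{channel} if $\sigma_A=\sum_{i\in A}\sigma_i$ equals $\pm1$. For a channel, put
$$
a_A=\sigma_A\sum_{i\in A}\sigma_ia_i,\qquad\Delta_A=\sigma_A\sum_{i\in A}\sigma_i\omega^0_{a_i}-\omega^0_{a_A}.
$$
Since $k^l$ has zero mass, zero momentum and $k^l\cdot\omega^0=0$, these two quantities are unchanged when $A$ is replaced by its complement.

Let $A_*=\{1,\dots,n-1\}$. Consider a monomial of zero momentum made of the legs of a set $A\subsetneq A_*$, with $\#A\ge2$, and of one more factor. It is relevant, and its exponent has length between $1$ and $n-1$. Nonzero elements of $\Lambda$ have length at least $n$. So this monomial belongs to $\Ec$ and is absent from $F$. For the same reason, if $A$ is a channel with $3\le\#A\le n-3$, then $\Delta_A$ is a nonconstant affine function of $v'$. It is nonzero almost surely, and in particular whenever Lemma \ref{isolated} applies.

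Put $c_{2i-1}=i!\,G^{(i)}(0)$. Define recursively, for channels $A$,
\begin{equation}\label{rec}
U_{\{i\}}=1,\qquad W_A=\sum_{\mathcal A}c_{\#\mathcal A}\prod_{A'\in\mathcal A}U_{A'},\qquad U_A=\frac{W_A}{\Delta_A}\quad(3\le\#A\le n-3),
\end{equation}
where $\mathcal A$ runs over the partitions of $A$ into at least three channels. We claim that
\begin{equation}\label{amplitude}
W_{A_*}=\beta_l^0\prod_a|k^l_a|!\ .
\end{equation}
To see this we use nilpotent amplitudes, a device from the computation of tree amplitudes in field theory \cite{RS}. Treat the variables $z_{(a,\pm1)}$ as independent, and let $x_1,\dots,x_{n-1}$ be commuting symbols with $x_i^2=0$. Let $y(t)$ be the solution of the linear equation obtained by adding, for each $i<n$, the term $x_i\exp(-\mathrm i\sigma_i\omega^0_{a_i}t)$ to the component $(a_i,\sigma_i)$. All power series evaluated at $y$ are finite sums.

By the previous paragraph and the conservation of mass and momentum, $X_F(y)$ has only one nonzero component. It has index $(j_l,1)$ and equals
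$$
-\mathrm i\,\beta_l^0\prod_a|k^l_a|!\ x_1\cdots x_{n-1}\,e^{-\mathrm i\omega^0_{j_l}t}.
$$
This is annihilated by every $x_i$, so $d\tau(y)X_F(y)=X_F(y)$. Thus $z=\tau(y)$ solves $\dot z=X_H(z)-X_F(y)$.

By Proposition \ref{NF}(ii), the product $\prod_{i\in A}x_i$ occurs in $z$ only if $A$ is a channel, and only in the component $(a_A,\sigma_A)$. Compare its coefficients in the equation, using $\partial_{\bar u}g=\sum_i\frac{G^{(i)}(0)}{(i-1)!}u^i\bar u^{i-1}$. For $A\subsetneq A_*$, we find by induction that its coefficient in $z(0)$ is $U_A$. For $A=A_*$ we have $\Delta_A=0$, and we find \eqref{amplitude}.

Expanding \eqref{rec} expresses $W_{A_*}$ as a sum over the trees with leaves $1,\dots,n$ in which every edge separates the leaves into two channels. An inner vertex of degree $i+1\geq4$ carries the factor $c_i$, and an inner edge carries $1/\Delta_A$, where $A$ is either of its two sides.

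\medskip
\emph{Step 2: extremal channels.} Order $\Z^d$ lexicographically, and let
$$
A^\pm=\{i:\ \pm\sigma_ia_i>0\}.
$$
Each of these two sets contains $4(r+1)$ block legs of each sign. In addition, $A^+$ contains $(j_{l-1},1)$ and $p$ copies of each of $(b_l,1)$, $(-b_l',-1)$, $(b_0,1)$, $(-b_0,-1)$. The set $A^-$ contains $(j_l,-1)$ and $p$ copies of each of $(-b_l,1)$, $(b'_l,-1)$. So $A^\pm$ are complementary channels, with $\sigma_{A^\pm}=\pm1$.

The set $A^+$ is the unique maximizer of $\sum_{i\in A}\sigma_ia_i$. Hence the only edge with $a_A=a_{A^+}$ is the one which separates $A^+$ from $A^-$, and
\begin{equation}\label{split1}
W_{A_*}=W'+\frac{W_{A^+}W_{A^-}}{\Delta_{A^+}},
\end{equation}
where no denominator in $W'$ or $W_{A^\pm}$ belongs to a channel of momentum $a_{A^+}$.

Next let $A\subset A^+$ satisfy $\sigma_A=1$ and $\#A\ge4p+1$. Form $\hat A$ by removing from $A$, for each sign, $p$ legs of that sign with the smallest values of $\sigma_ia_i$. Let $A'\subsetneq A$ be a channel which occurs in a nonzero term of $W_A$. If $\sigma_{A'}=-1$, then $a_{A'}<0<a_{\hat A}$. If $\sigma_{A'}=1$, then $A\setminus A'$ has zero mass, and it has at least $2p$ legs because $c_i=0$ for $i<2p+1$. Hence $a_{A'}\le a_{\hat A}$. Equality holds only if $A'$ is obtained from $\hat A$ by exchanging identical legs. In that case $A'$ is a part of the partition in \eqref{rec}, and the other parts are $2p$ singletons. Therefore
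\begin{equation}\label{split2}
W_A=W'+\frac{n_A\,c_{2p+1}W_{\hat A}}{\Delta_{\hat A}},
\end{equation}
where $n_A\ge1$ is an integer, and no denominator in $W'$ or $W_{\hat A}$ belongs to a channel of momentum $a_{\hat A}$. The same holds inside $A^-$, with all signs reversed.

Apply \eqref{split2} repeatedly, starting from $A^+$ and from $A^-$. As $p$ divides $r+1$, the block legs are removed first, and then, in $A^+$, the legs at $\pm b_0$. On each side we end with $2p+1$ legs, for which $W_A=c_{2p+1}\ne0$. Together with \eqref{split1}, we have used at most $n/2$ identities.

\medskip
\emph{Step 3: cancellations are unlikely.} For each channel $A$ in these two decreasing sequences, $a_A$ is the sum of $j_{l-1}$ or $j_l$, of $p(b_l+b'_l)$, and of a contribution of the blocks. The first coordinate of this contribution lies between $0$ and $16(r+1)B^{1/\theta}<D$. So the first coordinate of $a_A$ exceeds $|j_0|$ and lies in $[2pD,2pD+D)$ modulo $4pD$. All the $j_{l'}$ are multiples of $4pDe_1$, and the other modes of the chain are smaller than $j_0$. Hence $a_A$ is outside the support of every $k^{l'}$.

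It follows that $v_{a_A}$ affects neither the frequencies of the legs nor those of the tuning modes. Each of our identities thus has the form
$$
W=W'+\frac{W''}{\Delta'-v_a},
$$
where $W'$, $W''$, $\Delta'$ are real and independent of $v_a$, and $|a|+|\Delta'|\le\lambda^C$. Condition on the other coordinates of $v'$. The inequality $|W|<e^{-\lambda}|W''|$ confines $1/(\Delta'-v_a)$ to an interval of length $2e^{-\lambda}$. It therefore confines $v_a$ to a set of measure at most $\lambda^Ce^{-\lambda}$, and the density of $v_a$ is at most $\lambda^C$.

Outside an event of probability $\lambda^Ce^{-\lambda}$, none of these inequalities holds, for any $l$. Then $|W_{A_*}|\ge e^{-n\lambda/2}\min(1,|c_{2p+1}|)^n$. Since $\prod_a|k^l_a|!\le C^n$, the lemma follows from \eqref{amplitude}.
\end{proof}

The terms of $\beta_l(I)$ of higher order in $I$ may be much larger than $\beta_l^0$. We handle them by a classical minimum modulus argument. To $\Omega\in[\mu,2\mu]^s$ we associate
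\begin{equation}\label{real}
\zeta=\Omega_1^{1/(2p+1)}\in[e^{-p\lambda},2e^{-p\lambda}],\qquad\vartheta=\Omega/\Omega_1 .
\end{equation}

\begin{lemma}\label{cartan}
Let $v'$ satisfy the conclusions of Lemmas \ref{isolated} and \ref{tree}. Outside a set of $\Omega\in[\mu,2\mu]^s$ of Lebesgue measure at most $\lambda^Ce^{-\lambda}\mu^s$, we have
\begin{equation}\label{flower}
|f_l(\zeta,\vartheta)|\ge e^{-11n\lambda}\qquad\text{for all }l .
\end{equation}
\end{lemma}

\begin{proof}
Fix $l$ and $\vartheta$, and let $\phi(x)=f_l(e^{-p\lambda}x,\vartheta)$. Then $|\phi|\le e^{n\lambda}$ on $|x|\le e^{\lambda/2}$, and $|\phi(0)|\ge e^{-n\lambda}$. By Jensen's formula, $\phi$ has at most $5n$ zeros $x_i$ in the disc $|x|<4$.

Divide $\phi$ by the corresponding Blaschke factors of this disc. The quotient $\phi_1$ has no zero there, and satisfies $|\phi_1|\le e^{n\lambda}$ and $|\phi_1(0)|\ge e^{-n\lambda}$. Harnack's inequality, applied to $n\lambda-\ln|\phi_1|$, gives $|\phi_1|\ge e^{-5n\lambda}$ on $|x|\le2$. On this smaller disc, each Blaschke factor has modulus at least $|x-x_i|/6$.

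Hence $|\phi(x)|\ge e^{-11n\lambda}$ for all $x\in[1,2]$ at distance at least $e^{-\lambda}$ from the zeros. The excluded set has length at most $10ne^{-\lambda}$. We conclude by Fubini's theorem, since the Jacobian of $(x,\vartheta_2,\dots,\vartheta_s)\mapsto\Omega$ is $O(\mu^s)$.
\end{proof}

We can now let the chain depend on $V$.

\begin{proposition}\label{good}
For almost every $V$ and every large enough power of two $\lambda$, there is a chain for which $\Omega\in[\mu,2\mu]^s$, the conclusion of Lemma \ref{isolated} holds, and \eqref{flower} holds.
\end{proposition}

\begin{proof}
Fix a chain. Recall that $\Omega$ has density at most $\lambda^C$ given $v'$. By Lemmas \ref{isolated}, \ref{tree} and \ref{cartan}, the probability that $\Omega\in[\mu,2\mu]^s$ while one of the other two properties fails is at most $\lambda^C\mu^se^{-\eta\lambda}$. By \eqref{count}, the probability that this happens for some chain is at most
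$$
\lambda^C16^{rs}e^{-\eta\lambda}\le e^{-\eta\lambda/2},
$$
provided $r/\lambda$ is small. With Proposition \ref{exist}, a suitable chain exists with probability at least $1-C\lambda^{-1/4}$. The failure probabilities are summable over the powers of two, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Bootstrap argument}

Fix $V$, $\lambda$ and a chain as in Proposition \ref{good}. Let $I$ be the positive actions defined by \eqref{curve}, Lemma \ref{tuning} and \eqref{real}, and write $\tilde\omega_a=\tilde\omega_a(I)$. We consider the solution of $H_0+F$ with datum
$$
y_a(0)=\sqrt{I_a}\quad(a\in S),\qquad y_{j_0}(0)=\alpha^{50},\qquad y_a(0)=0\quad\text{otherwise}.
$$
In $\|y(0)\|_\rho$, the mode $0$ and the tuning modes contribute $O(e^{-\lambda})$. Each mode of $S_0$ contributes at most $4e^{-\rho B}$, each reservoir at most $4\alpha^{1/(2p)}$ by \eqref{sizes}, and $j_0$ contributes $\alpha^{25}$. Thus
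\begin{equation}\label{datum}
\|y(0)\|_\rho\le Ce^{-\lambda}.
\end{equation}

The effective couplings are $\Gamma_l=\beta_l(I)\prod_{a\in S}I_a^{|k^l_a|/2}$. This product contains $6p$ reservoir amplitudes, each in $[\alpha^{1/p},4\alpha^{1/p}]$, and $16(r+1)$ block amplitudes, each in $[e^{-3\rho B},e^{-\lambda}]$. From \eqref{fupper}, \eqref{flower} and $n\le17r$, we obtain
\begin{equation}\label{Gamma}
\alpha^6e^{-250\rho L}\le|\Gamma_l|\le\alpha^6 .
\end{equation}
Set
$$
h=e^{-250\rho(s+1)L},\qquad T=h\,\alpha^{-6}.
$$
By \eqref{alpha}, we have $T\le e^{C\Phi(\lambda)}$ and $h^{s+1}\ge\alpha^{1/4}$. Note also that any factor $e^{C\lambda}$ is $\alpha^{-o(1)}$.

\begin{lemma}\label{dyn}
The solution exists in $\Lc_0$ on $[0,T]$, where $\|y(t)\|_0\le Ce^{-\lambda}$, and $|y_{j_s}(T)|\ge\alpha^{51}$.
\end{lemma}

\begin{proof}
We work on the largest interval $[0,T']\subset[0,T]$ on which
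\begin{equation}\label{boot}
|y_a|\le2\sqrt{I_a}\quad(a\in S),\qquad\sum_{a\notin S}|y_a|\le2\alpha^{50}.
\end{equation}
There $\|y\|_0\le Ce^{-\lambda}$. We apply \eqref{gain} to three kinds of terms of $X_F$.
\begin{itemize}
\item The terms with at least two normal factors contribute $O(\alpha^{99})$.
\item The terms with at least $N_0$ factors in $S_0$ contribute $O(e^{-BN_0})=O(\alpha^{100})$.
\item The terms with at least $\lambda^2$ factors contribute $O(e^{-\lambda^3/2})=O(\alpha^{100})$.
\end{itemize}
These cover all of $X_{F^\flat}$. They also cover the components in $S$ of the vector fields of all terms in \eqref{structure} other than $Z$. With $I(t)=(|y_a(t)|^2)_{a\in S}$, we thus have
$$
i\dot y_a=\tilde\omega_a(I(t))\,y_a+O(\alpha^{99}),\qquad a\in S .
$$
The frequencies are real and $T\le\alpha^{-6}$, so $|y_a(t)|=\sqrt{I_a}+O(\alpha^{93})$. By \eqref{coef}, it follows that $|\tilde\omega_a(I(t))-\tilde\omega_a|\le\alpha^{92}$ for all $a\in\Z^d$. Integrating once more,
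\begin{equation}\label{torus}
y_a(t)=\sqrt{I_a}\,e^{-i\tilde\omega_at}+O(\alpha^{85}),\qquad a\in S .
\end{equation}
The moduli of the normal modes other than $j_0,\dots,j_s$ are affected only by $F^\flat$. Their sum is therefore $O(\alpha^{93})$.

Now put $\psi_l=e^{i\tilde\omega_{j_l}t}y_{j_l}$. A term of $X_{F^\sharp}$ in a normal component has one normal factor and at least $8p$ reservoir factors. By \eqref{coef}, these terms contribute at most $e^{C\lambda}\alpha^{58}$. In the remaining terms of \eqref{structure} we insert \eqref{torus}, which produces a smaller error, again by \eqref{coef}. The oscillating factors cancel because $k^l\cdot\tilde\omega=0$. With $\Gamma_0=\Gamma_{s+1}=0$, we obtain
$$
i\dot\psi_l=\Gamma_l\psi_{l-1}+\overline{\Gamma_{l+1}}\,\psi_{l+1}+O(\alpha^{57}),\qquad0\le l\le s .
$$
Let $\mathsf M$ be the tridiagonal matrix of this system. Its norm on $\ell^1$ is at most $2\alpha^6$, so $T\|\mathsf M\|\le2h=o(1)$ and
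$$
\psi(t)=e^{-it\mathsf M}\psi(0)+O(\alpha^{51}).
$$
In particular $\sum_{a\notin S}|y_a|\le(1+o(1))\alpha^{50}$. Since $\sqrt{I_a}\ge\alpha$ on $S$, all the inequalities in \eqref{boot} are strict. Hence $T'=T$.

The entry $(s,0)$ of $\mathsf M^i$ vanishes for $i<s$, and equals $\Gamma_1\cdots\Gamma_s$ for $i=s$. By \eqref{Gamma},
$$
\big|(e^{-iT\mathsf M})_{s,0}\big|\ge\frac{h^se^{-250\rho sL}}{s!}-(2h)^{s+1}=h^{s+1}\Big(\frac{e^{250\rho L}}{s!}-2^{s+1}\Big)\ge\alpha^{1/4}.
$$
Thus $|y_{j_s}(T)|\ge\alpha^{50+1/4}-C\alpha^{51}\ge\alpha^{51}$.
\end{proof}

We can now finish the proof of Theorem \ref{instab}. The function $u=\tau(y)$ solves \eqref{nls} on $[0,T]$. By \eqref{tau}, \eqref{datum} and Lemma \ref{dyn},
$$
\|u(0)\|_\rho\le Ce^{-\lambda},\qquad\|u(T)\|_0\le Ce^{-\lambda}.
$$
Suppose that $\|u(T)\|_{\rho'}\le e^\lambda$. H\"older's inequality gives
$$
\|u(T)\|_{\rho'/4}\le\|u(T)\|_{\rho'}^{1/4}\,\|u(T)\|_0^{3/4}\le Ce^{-\lambda/2},
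$$
and then $\|y(T)\|_{\rho'/4}\le Ce^{-\lambda/2}$ by \eqref{tau}. On the other hand, \eqref{sizes} and the choice of $\nu$ give
$$
\|y(T)\|_{\rho'/4}\ge\alpha^{51}e^{\rho'|j_s|^\theta/4}\ge\exp\Big(\Big(\frac94-\frac{51}{25}\Big)\rho|j_0|^\theta\Big)\ge1 .
$$
This contradiction shows that $\|u(T)\|_{\rho'}>e^\lambda$. Given a small $\eps$, it remains to take for $\lambda$ the power of two in $[2|\ln\eps|,4|\ln\eps|)$.\qed

\appendix

\section{Proof of the non resonance condition}\label{appA}

We prove Proposition \ref{nonres}, treating the two free indices as in \cite{BG06,FG}. If $k_a\ne0$, conditioning on all variables except $v_a$ gives
\begin{equation}\label{strip}
\mathbb P\big(\operatorname{dist}(k\cdot\omega,\Z)<x\big)\le Cx(1+|a|)^m .
\end{equation}
Put $\gamma_1=e^{-3\eta\lambda}$ and $N_1=e^{4\eta\lambda/m}$. By \eqref{strip}, outside an event of probability $\lambda^Ce^{-2\eta\lambda}$, we have $\operatorname{dist}(k'\cdot\omega,\Z)\ge\gamma_1$ for all nonzero $k'\in\Tc$.

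Suppose first that $k''=\pm[a]\pm[b]$ with $|a|,|b|\ge N_1$. Then $\operatorname{dist}(k''\cdot\omega,\Z)\le RN_1^{-m}\le\gamma_1/2$. If $k'\ne0$, we get $|k\cdot\omega|\ge\gamma_1/2\ge2\gamma$. If $k'=0$, zero momentum and $k\ne0$ force $k=\pm([a]+[-a])$, so that $|k\cdot\omega|\ge1$.

In the remaining case, at most one index of $k''$ has modulus at least $N_1$. By zero momentum, $k$ is then supported in $|a|\le N_1+\lambda^{8/\theta}\le2N_1$. There are at most $Ce^{\eta\lambda}N_1^{2d}$ such $k$. By \eqref{strip}, the probability that one of them satisfies $|k\cdot\omega|<2\gamma$ is at most
$$
Ce^{\eta\lambda}N_1^{2d+m}\gamma=Ce^{-3\eta\lambda}.
$$
The two exceptional events have total probability at most $e^{-\eta\lambda}$.\qed

\section{Proof of the existence of resonant chains}\label{appB}

We prove Proposition \ref{exist}. Since $s$ is fixed, it is enough to treat one value of $l$. To each block $\mathfrak b$ we associate the random variable $Y=\mathfrak b\cdot v$. These variables and $\mathfrak c^l\cdot v$ are independent. Put $\varpi=8RB^{-m/\theta}$. For an ordinary block, $|Y|\le\varpi$ and $Y$ has density at most $C/\varpi$.

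For a set $X\subset[-\varpi,\varpi]$ of Lebesgue measure $|X|$, let
$$
X(Y)=\big((X+Y)\cup(X-Y)\big)\cap[-\varpi,\varpi].
$$
Then $\frac12|X|\le|X(Y)|\le2|X|$. For the lower bound, translate $X\cap[0,\varpi]$ by $-|Y|$, or $X\cap[-\varpi,0]$ by $|Y|$, whichever is larger. Moreover, a given point belongs to $X(Y)$ with probability at most $C|X|/\varpi$. So for two different ordinary blocks,
$$
\mathbb E\,|X(Y)\cap X(Y')|\le C|X|^2/\varpi .
$$

Let $X_0=[\mu,2\mu]$, and let $X_i=\bigcup_YX_{i-1}(Y)$, where $Y$ runs over the $q$ variables of the $i$-th group. If $x\in X_r$, one can choose a variable $Y_i$ in each group, and signs, so that $x+\sum\pm Y_i\in[\mu,2\mu]$. The Cauchy--Schwarz inequality, applied to the sum of the indicator functions, gives
$$
\frac1{|X_i|}\le\frac{\sum_{Y,Y'}|X_{i-1}(Y)\cap X_{i-1}(Y')|}{(q|X_{i-1}|/2)^2}.
$$
Taking the expectation, first with respect to the $i$-th group, we get
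$$
\mathbb E\,\frac1{|X_i|}\le\frac8q\,\mathbb E\,\frac1{|X_{i-1}|}+\frac C\varpi .
$$
By \eqref{defr} and $q\ge16$, this yields $\mathbb E\,|X_r|^{-1}\le C/\varpi$. By Markov's inequality, $|X_r|\ge\varpi\lambda^{-1/4}$ with probability at least $1-C\lambda^{-1/4}$.

It remains to find a tuning block such that $\mathfrak c^l\cdot v+Y\in X_r$. For a tuning block, $Y$ is a sum of eight independent centred uniform variables, whose ranges are comparable to $\lambda^{-m/\theta}$. Its density is thus at least $c\lambda^{m/\theta}$ on the interval $|Y|\le c\lambda^{-m/\theta}$, with $c$ independent of $K$. For large $K$ this interval contains $[-2\varpi,2\varpi]$. We also have $|\mathfrak c^l\cdot v|\le(6p+2)RD^{-m}\le\varpi$.

Condition on $\mathfrak c^l\cdot v$ and on $X_r$, with $|X_r|\ge\varpi\lambda^{-1/4}$. The $\lfloor\sqrt\lambda\rfloor$ tuning blocks then succeed independently, each with probability at least $c'\lambda^{-1/4}$. They all fail with probability at most $\exp(-c'\lambda^{1/4}/2)$.\qed

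\end{document}
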